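\documentclass{amsart}
\usepackage{amsmath,amssymb,epigraph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{q}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\hh}{HH}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sd}{sd}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cI{\mathcal I}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cT{\mathcal T}
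\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\PP{\mathbb P}
\def\sH{\mathsf H}\def\sS{\mathsf S}\def\sT{\mathsf T}
\def\ot{\otimes}\def\bt{\boxtimes}
\newcommand{\op}{{\rm op}}
\newcommand{\Id}{{\rm id}}

\begin{document}

\title{Phantoms in products of indecomposable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that semiorthogonal indecomposability of derived categories is not preserved by products. We construct a smooth projective complex variety $X$ whose derived category has no nontrivial semiorthogonal decomposition, while the derived category of every sufficiently high power $X^m$ contains a phantom. It follows that there is an indecomposable variety whose square is decomposable. The variety $X$ is a free quotient, by a group of order three, of the product of an elliptic curve and a Calabi--Yau variety. Our main tool is a gluing construction which converts a functor with a retraction into a fully faithful functor. As a second application, we find a Calabi--Yau variety and a Fano variety whose product has a semiorthogonal decomposition that is not induced from the Fano factor.
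\end{abstract}

\maketitle

\epigraph{\it One basic question is to identify which smooth proper varieties have indecomposable derived categories\dots}{D. Pirozhkov, \cite{Pi}}

\tableofcontents

\section{Introduction}

A smooth projective complex variety $X$ is called \emph{indecomposable} if its derived category $\Perf(X)=D^b(X)$ has no nontrivial semiorthogonal decomposition. The subject of this paper is the behavior of this property under products.

\begin{q}\label{question}
If $X$ and $Y$ are indecomposable, is $X\times Y$ indecomposable?
\end{q}

The standard criteria point towards a positive answer. Varieties with trivial canonical bundle are indecomposable \cite{Br}, and so are curves of positive genus \cite{Ok1}. More generally, it suffices that the canonical system have no base points, by Kawatani and Okawa \cite{KO}, or that the paracanonical system have none, by Lin \cite{L1}. Both of these conditions pass to products. The strongest result known to us is due to Pirozhkov \cite{Pi}. He proves that if $Y$ is finite over an abelian variety, or is built from such varieties by suitable fibrations, then every semiorthogonal decomposition of $X\times Y$ is induced from one of $X$. For such $Y$ the answer is therefore yes, whatever the reason for the indecomposability of $X$. To our knowledge, the general question has remained open.

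We will show that the answer is no.

\subsection{Products}
Recall that a \emph{phantom} is a nonzero admissible subcategory whose Grothendieck group and Hochschild homology vanish. A phantom in $\Perf(X)$ is necessarily a proper subcategory, so it gives a nontrivial semiorthogonal decomposition.

\begin{theorem}\label{main}
There are a smooth projective complex variety $X$, with canonical bundle of order three, and an integer $N$ such that
\begin{enumerate}
\item $X$ is indecomposable;
\item for every $m\geq N$, the category $\Perf(X^m)$ contains a phantom.
\end{enumerate}
\end{theorem}

Taking the last indecomposable term of the sequence $X,X^2,X^4,\dots$, we obtain the following.

\begin{cor}\label{square}
There is an indecomposable smooth projective complex variety $Y$ such that $Y\times Y$ is decomposable.
\end{cor}

The variety in the theorem has a simple description. Let $S$ be the del Pezzo surface of degree six, with the action of $G=\ZZ/3$ which cyclically permutes the coordinates of $\PP^2$. Let $Z\subset S^n$ be a general $G$-invariant anticanonical divisor, for a suitable large $n$, and let $E$ be the elliptic curve with complex multiplication by cube roots of unity. Then
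$$
X=(E\times Z)/G.
$$
We prove in Section~\ref{elliptic} that every quotient of this shape is indecomposable. It has neither canonical forms nor one-forms, so the criteria above do not apply.

\subsection{Calabi--Yau factors}
The same construction shows that Pirozhkov's theorem on induced decompositions does not extend from abelian varieties to Calabi--Yau varieties.

\begin{theorem}\label{cy}
There are a simply connected smooth projective variety $Z$, with $\omega_Z\simeq\cO_Z$ and $H^i(Z,\cO_Z)=0$ for $0<i<\dim Z$, and an integer $N$ such that $\Perf(Z\times S^N)$ contains a phantom which is not of the form $\Perf(Z)\ot\cC$ for any subcategory $\cC\subset\Perf(S^N)$.
\end{theorem}

\begin{remark}
It is observed in \cite{Pi} that a K3 surface containing a smooth rational curve fails a noncommutative form of stable indecomposability. The category which witnesses that failure is the derived category of the curve, rather than that of a product.
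\end{remark}

\subsection{Gluing and partial Serre duality}
Restriction from a Fano variety to an anticanonical divisor is not fully faithful. The error term is a shift of the Serre bimodule $\sS(a,a')=\Hom(a',a)^*$, which does not vanish on any nonzero object. In a product, however, the error terms involve Serre duality in only some of the factors, and such terms can vanish. Writing $\sH$ for the bimodule $\Hom$, we can state our two technical results as follows.

\begin{theorem}\label{technical}
There is a phantom $\cQ$, defined over $\QQ$, with the following properties.
\begin{enumerate}
\item For any finite group $G$, the category $\cQ$ with the trivial action embeds equivariantly in the derived category of a finite poset on which $G$ acts freely.
\item There are derived categories of finite posets $\cE,\cB$ and an embedding $\cQ\to\cE\ot\cB$ along which the bimodule $\sS_\cE\bt\sH_\cB$ restricts to zero.
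\end{enumerate}
\end{theorem}

We use the first assertion to place a copy of $\cQ\ot\cB\ot\cE$ on $S^n$ in such a way that $G$ acts trivially on it. In a power of $X$, the second assertion then allows each factor to remove the error term of the preceding one. The error term of the last factor is removed by one more copy of $\cB$, which is assembled from the fixed points of all the elliptic curves.

\begin{remark}
The first phantoms were found by Gorchinskiy and Orlov \cite{GO}, on products of surfaces which are themselves decomposable, and by B\"ohning, Graf von Bothmer, Katzarkov and Sosna \cite{BGKS}. Our $\cQ$ is the phantom found by Krah \cite{Kr} on a rational surface.

Orlov \cite{Or} proved that a gluing of geometric categories is geometric, and Section~\ref{combinatorial} gives an analogue for posets. Theorem~\ref{technical}(1) is an equivariant relative of Efimov's embedding of phantoms into categories with full exceptional collections \cite{Ef}. The idea of removing a finiteness obstruction by applying Thomason's theorem \cite{Th} to the diagonal of a phantom is due to Efimov.
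\end{remark}

\section{Preliminaries}\label{prelim}

In this section, we fix notation and collect the standard facts that we will need. The ground field $k$ is $\QQ$ in Sections~\ref{posets}--\ref{retractions}, and $\CC$ afterwards.

\subsection{Categories and kernels}\label{kernels}
By a \emph{category} we mean a small idempotent complete stable $k$-linear $\infty$-category, or equivalently a dg category up to Morita equivalence. Functors are exact and $k$-linear, and $\Hom$ denotes the mapping complex. An \emph{embedding} is a fully faithful functor.

The tensor product $\cA\ot\cB$ is generated by objects $a\bt b$, whose mapping complexes are the tensor products of those of the factors. In particular, a tensor product of embeddings is an embedding. For varieties $X,Y$, we have
$$
\Perf(X)\ot\Perf(Y)\simeq\Perf(X\times Y);
$$
see \cite{To} and \cite[Theorem 1.2 and Section 4.1]{BFN}.

A category is \emph{saturated} if it is smooth and proper (see \cite{TV}). A saturated category $\cA$ is dualizable with dual $\cA^\op$. The evaluation is $\Hom$, and the coevaluation is an object $\Delta_\cA\in\cA\ot\cA^\op$. Thus functors are given by kernels,
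$$
\Fun(\cA,\cB)\simeq\cB\ot\cA^\op,
$$
and $\Delta_\cA$ is the kernel of the identity. Functors between saturated categories have adjoints on both sides, so the image of an embedding between them is admissible. Tensor products, opposites and admissible subcategories of saturated categories are saturated.

A \emph{bimodule} from $\cA$ to $\cB$ is a functor $M:\cA^\op\ot\cB\to\Perf(k)$. Every proper category $\cA$ carries the two bimodules
$$
\sH_\cA(a,a')=\Hom(a,a'),\qquad \sS_\cA(a,a')=\Hom(a',a)^*.
$$
They satisfy $\sH_{\cA\ot\cB}=\sH_\cA\bt\sH_\cB$ and $\sS_{\cA\ot\cB}=\sS_\cA\bt\sS_\cB$. For a functor $F:\cA\to\cB$ and a bimodule $M$ on $\cB$, we write $F^*M=M(F-,F-)$. By definition, $F$ is an embedding when $\sH_\cA\to F^*\sH_\cB$ is an equivalence, and then also $F^*\sS_\cB\simeq\sS_\cA$.

For saturated $\cA$, the bimodule $\sS_\cA$ is represented by the Serre functor. The complex of natural transformations from the identity to the Serre functor is therefore the complex of bimodule maps $\sH_\cA\to\sS_\cA$. By adjunction, this is the linear dual of the Hochschild chain complex. In terms of kernels, we have
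\begin{equation}\label{hochschild}
\End(\Delta_\cA)\simeq\hh^*(\cA),\qquad
(\sS_\cA\bt\sH_{\cA^\op})(\Delta_\cA,\Delta_\cA)\simeq\hh_*(\cA)^*.
\end{equation}

For a finite group $G$, a \emph{$G$-category} is a functor from $BG$ to categories, and $\cA^G$ denotes its category of equivariant objects. Equivariance is always understood in the homotopy coherent sense. Adjoints of equivariant functors are equivariant.

\subsection{Gluing}\label{gluing}
Let $M$ be a bimodule from $\cA_1$ to $\cA_2$. The \emph{gluing} $\langle\cA_1,\cA_2\rangle_M$ is generated by copies of $\cA_1$ and $\cA_2$, with
$$
\Hom(a_1,a_2)=M(a_1,a_2),\qquad\Hom(a_2,a_1)=0.
$$
It is saturated if $\cA_1$ and $\cA_2$ are, and shifting $M$ does not change it up to equivalence. We refer to \cite{KL,Or} for details. Two embeddings $\iota_j:\cA_j\to\cC$ with $\Hom(\iota_2-,\iota_1-)=0$ and $\Hom(\iota_1-,\iota_2-)\simeq M$ extend to an embedding of the gluing in $\cC$.

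Given functors $F_j:\cP\to\cA_j$, a map of bimodules $\sH_\cP\to M(F_1-,F_2-)$ is the same as a natural transformation $\phi:F_1\to F_2$ of functors to the gluing. By semiorthogonality, its cone $\Phi$ satisfies
\begin{equation}\label{cone formula}
\Hom(\Phi p,\Phi p')\simeq
\Hom(F_1p,F_1p')\times_{M(F_1p,F_2p')}\Hom(F_2p,F_2p'),
\end{equation}
where the two maps are given by composition with $\phi$. These constructions are functorial in the data, and so they apply equally to $G$-categories.

\subsection{Posets}\label{posets}
All posets are finite. We write $C_*(\Sigma)$ for the rational chains of the nerve of a poset $\Sigma$, and $\widetilde C_*(\Sigma)$ for the reduced chains.

Let $\cD(\Sigma)$ be the category of presheaves on $\Sigma$ with values in $\Perf(\QQ)$. It is saturated. The representable presheaves $P_v$ form a full exceptional collection, and $\Hom(P_v,P_w)$ is $\QQ$ if $v\leq w$ and zero otherwise. We have $\cD(\Sigma)\ot\cD(\Sigma')\simeq\cD(\Sigma\times\Sigma')$ and $\cD(\Sigma)^\op\simeq\cD(\Sigma^\op)$.

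For a monotone map $f:T\to\Sigma$, the pullback $f^*$ has a left adjoint $f_!$, with $f_!P_t=P_{f(t)}$. So $f_!$ is an embedding when $f$ is the inclusion of a full subposet. If $T'\subset T$ is downward closed and $\QQ_{T'}$ is the constant presheaf on $T'$ extended by zero, the formula for Kan extensions gives
\begin{equation}\label{kan}
(f_!\QQ_{T'})(v)\simeq C_*\{t\in T' : v\leq f(t)\}.
\end{equation}
Applying this to the counit $f_!f^*P_w\to P_w$, we obtain a criterion:
\begin{equation}\label{criterion}
\text{$f^*$ is an embedding if $\{t: v\leq f(t)\leq w\}$ is contractible for all $v\leq w$.}
\end{equation}

We set $I=\{0<1\}$ and $\cI=\cD(I)$. This is the derived category of the $A_2$ quiver, so $\hh^*(\cI)=\QQ$, and hence $\hh^*(\cI^{\ot r})=\QQ$ for all $r$.

\subsection{A rational phantom}
We fix once and for all a category $\cQ$ as in the following lemma.

\begin{lemma}\label{krah}
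There is a nonzero saturated category $\cQ$ over $\QQ$, which embeds in a saturated category with a full exceptional collection, such that $\hh_*(\cQ)=0$ and $K_0(\cQ\ot\cA)=0$ for every category $\cA$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{Kr}, the blow-up of $\PP^2_\CC$ in ten general points has an exceptional collection of thirteen line bundles $L_i$ which is not full. The generality required there is the vanishing of $H^0$ for finitely many line bundles. This is a Zariski open condition, so we can take the ten points to be rational. The surface and the $L_i$ are then defined over $\QQ$. Let $\cT$ be the derived category of this surface over $\QQ$, and let $\cQ\neq0$ be the orthogonal of the $L_i$.

By the blow-up formula, $\cT$ also has a full exceptional collection of length thirteen. Additivity shows that $\hh_*(\cQ)=0$, that the classes of the $L_i$ form a basis of $K_0(\cT)\simeq\ZZ^{13}$, and that $K_0(\cT\ot\cA)\simeq K_0(\cT)\ot K_0(\cA)$. Thus the last group is spanned by the subcategories $L_i\bt\cA$, and the complementary summand $K_0(\cQ\ot\cA)$ is zero.
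\end{proof}

\section{Combinatorial categories}\label{combinatorial}

In this section, we study the categories which embed in derived categories of posets. We first show that they are closed under gluing (Proposition~\ref{closed}). We then show that they all embed in tensor powers of one small category (Proposition~\ref{stars}). Throughout, $G$ is a finite group.

\subsection{Definition and closure under gluing}

\begin{definition}
A saturated $G$-category is $G$-combinatorial if it admits an equivariant embedding in $\cD(\Sigma)$, for some poset $\Sigma$ with a free action of $G$. When $G$ is trivial, we say simply that it is combinatorial.
\end{definition}

The opposite of a combinatorial category is combinatorial. The tensor product of a $G$-combinatorial category with a combinatorial category, the latter carrying the trivial action, is $G$-combinatorial.

\begin{prop}\label{closed}
The gluing of two $G$-combinatorial categories along an equivariant bimodule is $G$-combinatorial.
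\end{prop}

For the proof, we first realize the bimodule by chains on posets, and then realize those chains as mapping complexes. Given a $G$-poset $\Gamma$, a \emph{$\Gamma$-family} consists of a $G$-poset $U$ and nonempty full subposets $U(i)\subset U$, for $i\in\Gamma$, such that $U(i)\subset U(i')$ for $i\leq i'$, and $gU(i)=U(gi)$ for $g\in G$. The action on $U$ need not be free.

\begin{lemma}\label{realize}
Suppose that $G$ acts freely on $\Gamma$, and let $M:\Gamma\to\Perf(\QQ)$ be an equivariant diagram. Then there are a $\Gamma$-family $U$, an integer $m$, and an equivariant equivalence $\widetilde C_*(U(-))\simeq M[m]$.
\end{lemma}

\begin{proof}
Evaluation at $j\in\Gamma$ is corepresented, on equivariant diagrams, by
$$
R_j(i)=\bigoplus_{g\in G,\ gj\leq i}\QQ.
$$
Since the action is free, the $R_j$, for $j$ in a set of orbit representatives, form a full exceptional collection. Hence $M$ is obtained from zero by finitely many operations $M'\mapsto\cone(R_j[e]\to M')$. The zero diagram is realized by the constant family with one point. It remains to pass through one such operation, assuming that $U$ realizes $M'[m]$.

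The map $R_j[e]\to M'$ is a class in $\widetilde H_{e+m}(U(j),\QQ)$. Rescaling this class does not change the cone. We may also increase $m$ by one, by adjoining to $U$ and to every $U(i)$ two incomparable $G$-fixed elements above all the others. This suspends the nerves. The stable Hurewicz map is a rational isomorphism \cite{Se}, so after suspending and rescaling we may assume that the class is spherical. By simplicial approximation, it is then the image of the fundamental class under a monotone map $f:L\to U(j)$, where the nerve of $L$ is a sphere.

For each $g\in G$, adjoin to $U$ a copy $L_g=\{l_g\}$ of $L$ and a further element $c_g$. The new relations are $c_g<l_g$, and $u<l_g$ whenever $u\leq gf(l)$. The group permutes the new elements through their subscripts. Set
$$
U'(i)=U(i)\cup\bigcup_{gj\leq i}L_g,\qquad
U''(i)=U'(i)\cup\{c_g: gj\leq i\}.
$$
The map $l_g\mapsto gf(l)$ is a monotone retraction of $U'(i)$ onto $U(i)$ which is bounded above by the identity, so it is a homotopy equivalence. It is equivariant and compatible with the inclusions. The nerve of $U''(i)$ is obtained from that of $U'(i)$ by attaching a cone on each $L_g$ with $gj\leq i$. Therefore
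$$
\widetilde C_*(U''(-))\simeq\cone\big(R_j\ot\widetilde C_*(L)\to\widetilde C_*(U(-))\big)
\simeq\cone(R_j[e]\to M')[m].\qedhere
$$
\end{proof}

\begin{lemma}\label{span}
Let $G$ act freely on $\Sigma_1$ and $\Sigma_2$, and let $U$ be a $(\Sigma_1^\op\times\Sigma_2)$-family. Then the gluing of $\cD(\Sigma_1)$ and $\cD(\Sigma_2)$ along the bimodule $(P_v,P_w)\mapsto C_*(U(v,w))$ is $G$-combinatorial.
\end{lemma}

\begin{proof}
Let $T\subset\Sigma_1\times\Sigma_2\times U$ be the full subposet of triples $(v,w,u)$ with $u\in U(v,w)$. Order $\Sigma=\Sigma_1\sqcup T\sqcup\Sigma_2$ by the given orders on its three parts, together with
$$
v<(v',w',u)\ \text{ for } v\leq v',\qquad w<(v',w',u)\ \text{ for } w\leq w'.
$$
The action of $G$ on $\Sigma$ is free. Let $i:\Sigma_1\to\Sigma$ and $j:T\sqcup\Sigma_2\to\Sigma$ be the inclusions, and let $r:T\sqcup\Sigma_2\to\Sigma_2$ be the retraction sending $(v,w,u)$ to $w$. For $w\leq w'$, the poset $\{x:w\leq r(x)\leq w'\}$ has least element $w$. By \eqref{criterion}, we obtain equivariant embeddings
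$$
\iota_1=i_!:\cD(\Sigma_1)\to\cD(\Sigma),\qquad\iota_2=j_!r^*:\cD(\Sigma_2)\to\cD(\Sigma).
$$

Since $\Sigma_1$ is downward closed, we have $j^*i_!=0$, and so $\Hom(\iota_2-,\iota_1-)=0$. In the other direction, \eqref{kan} gives
$$
\Hom(\iota_1P_v,\iota_2P_w)\simeq C_*(T_{v,w}),\qquad
T_{v,w}=\{(v',w',u)\in T: v\leq v',\ w'\leq w\}.
$$
Projection to the last coordinate gives maps $T_{v,w}\to U(v,w)$ which are equivariant and natural in $(v,w)$. Each has the section $u\mapsto(v,w,u)$, and the inequalities
$$
(v',w',u)\geq(v,w',u)\leq(v,w,u)
$$
in $T_{v,w}$ show that this section is a homotopy inverse. Thus $\iota_1$ and $\iota_2$ extend to an equivariant embedding of the gluing.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{closed}]
Choose equivariant embeddings $\cA_j\to\cD(\Sigma_j)$ of the two categories. Their right adjoints are retractions, along which we can extend the bimodule $M$. So we may assume that $\cA_j=\cD(\Sigma_j)$. Then $M$ is an equivariant diagram on $\Sigma_1^\op\times\Sigma_2$. By Lemma~\ref{realize}, after a shift we have $M(P_v,P_w)=\widetilde C_*(U(v,w))$ for some family $U$.

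To pass to unreduced chains, let $U^+$ be $U$ with a greatest element adjoined. Define a $((\Sigma_1\times I)^\op\times\Sigma_2)$-family by
$$
U^+((v,1),w)=U(v,w),\qquad U^+((v,0),w)=U^+.
$$
By Lemma~\ref{span}, the corresponding gluing of $\cD(\Sigma_1)\ot\cI$ and $\cD(\Sigma_2)$ is $G$-combinatorial. The object $e=\cone(P_0\to P_1)$ of $\cI$ is exceptional, so $-\bt e$ embeds $\cD(\Sigma_1)$ in the first component. Finally, $\Hom(P_v\bt e,P_w)$ is the fiber of $C_*(U(v,w))\to C_*(U^+)\simeq\QQ$, which is $M(P_v,P_w)$.
\end{proof}

A saturated category with a full exceptional collection is an iterated gluing of copies of $\Perf(\QQ)$. Taking $G$ to be trivial, we conclude the following.

\begin{cor}\label{Q comb}
Every saturated category over $\QQ$ with a full exceptional collection is combinatorial. In particular, $\cQ$ is combinatorial.
\end{cor}

\subsection{Cubes and stars}
Let $\Lambda=\{o\}\sqcup G$ be the poset in which $o$ is the least element and the elements of $G$ are pairwise incomparable. The group acts on it by fixing $o$ and translating the other elements.

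\begin{prop}\label{stars}\
\begin{enumerate}
\item Every combinatorial category embeds in $\cI^{\ot N}$ for some $N\geq1$.
\item Every nonzero $G$-combinatorial category embeds equivariantly in $\cD(\Lambda)^{\ot n}$, with the diagonal action, for some $n\geq|G|$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat $\cD(\Sigma)$. Sending $v$ to the indicator function of $\{x:x\leq v\}$ identifies $\Sigma$ with a full subposet of $I^\Sigma$. This proves (1).

For (2), let $\sd\Sigma$ be the poset of nonempty chains in $\Sigma$, ordered by inclusion. For $v\leq w$, the poset of chains $\sigma$ with $v\leq\max\sigma\leq w$ is contracted by $\sigma\subset\sigma\cup\{w\}\supset\{w\}$. By \eqref{criterion}, pullback along $\max$ is an equivariant embedding $\cD(\Sigma)\to\cD(\sd\Sigma)$.

Distinct elements of a $G$-orbit in a finite poset are incomparable, and the action on $\Sigma$ is free. So for $x\in\Sigma$ and a chain $\sigma$, there is at most one $g\in G$ with $gx\in\sigma$. Put $\lambda_x(\sigma)=g$ if there is one, and $\lambda_x(\sigma)=o$ otherwise. The resulting map $\lambda:\sd\Sigma\to\Lambda^\Sigma$ is monotone and equivariant. The chain $\sigma$ consists of those $x$ for which $\lambda_x(\sigma)$ is the identity of $G$, so $\lambda(\sigma)\leq\lambda(\sigma')$ implies $\sigma\subset\sigma'$. Thus $\lambda$ is the inclusion of a full subposet, and $\lambda_!$ is an embedding.
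\end{proof}

\section{Retractions and embeddings}\label{retractions}

In this section, we prove Theorem~\ref{technical}. For each of its two assertions, it is easy to write down a functor which has a retraction and has every required property except full faithfulness. We begin with a general procedure for correcting such a functor.

\subsection{Gluing along a retraction}

\begin{prop}\label{two blocks}
Let $F:\cP\to\cC$ and $\rho:\cC\to\cP$ be functors between saturated categories, with an equivalence $\rho F\simeq\Id$. Then there is a bimodule $M$ on $\cC$ with the following property. If $F_1,F_2:\cP\to\langle\cC,\cC\rangle_M$ denote the two copies of $F$, there is a natural transformation $\phi:F_1\to F_2$ whose cone is an embedding. If the given data are $G$-equivariant, then so are $M$ and $\phi$.
\end{prop}

\begin{proof}
Define
$$
M(c,c')=\Hom(c,F\rho c')\times_{\Hom(\rho c,\rho c')}\Hom(F\rho c,c'),
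$$
where both maps are obtained by applying $\rho$ and using $\rho F\simeq\Id$. For $p,p'\in\cP$, we then have
$$
M(Fp,Fp')\simeq\Hom(Fp,Fp')\times_{\Hom(p,p')}\Hom(Fp,Fp'),
$$
the fiber product of two copies of the map induced by $\rho$. Let $\phi$ correspond to the composite of $F:\Hom(p,p')\to\Hom(Fp,Fp')$ with the diagonal. Both definitions are functorial in the data, which proves the last assertion.

We can check full faithfulness on cohomology. Let $A$ be the cohomology of $\Hom(p,p')$. Using $F$ and $\rho$, write the cohomology of $\Hom(Fp,Fp')$ as $A\oplus K$, where $K$ is the kernel of $\rho$. Since $\rho$ is split surjective, the cohomology of $M(Fp,Fp')$ is
$$
(A\oplus K)\times_A(A\oplus K)=A\oplus K\oplus K.
$$
The component of $\phi$ at any object is $(\Id,\Id)$. So for a morphism $f$ from $Fp$ to $Fp'$, we have $\phi\circ f=(f,F\rho f)$ and $f\circ\phi=(F\rho f,f)$. Thus the difference of the two maps in \eqref{cone formula} is
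$$
(A\oplus K)\oplus(A\oplus K)\to A\oplus K\oplus K,\qquad
(a_1,k_1,a_2,k_2)\mapsto(a_1-a_2,\,k_1,\,-k_2).
$$
This map is surjective, and its kernel is the diagonal copy of $A$. That copy is exactly the image of $A$ under $(F_1,F_2)$, so $\cone(\phi)$ is fully faithful.
\end{proof}

\subsection{Trivial actions}
The following is Theorem~\ref{technical}(1). It is here that we use the vanishing of $K_0$.

\begin{prop}\label{trivial action}
For any finite group $G$, the category $\cQ$ with the trivial action is $G$-combinatorial.
\end{prop}

\begin{proof}
Let $\Theta_r=\{1,\dots,r\}\times G$, ordered by $(i,g)<(j,h)$ if and only if $i<j$. It carries a free action of $G$. The category $\cC_r=\cD(\Theta_r)^G$ is generated by the objects $R_i=\bigoplus_gP_{(i,g)}$, and left Kan extension embeds $\cC_r$ in $\cC_{r+1}$. The maps $\pi:\Theta_r\to\rm pt$ give compatible functors
$$
\pi_!:\cC_r\to\Perf(\QQ[G]),\qquad R_i\mapsto\QQ[G].
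$$
For $i\leq r$, the complex $\Hom(R_i,R_{r+1})=R_{r+1}(i,1_G)=\QQ[G]$ is mapped isomorphically onto $\End_{\QQ[G]}(\QQ[G])$.

Put $\cM=\cQ\ot\cQ^\op$, and write $\gamma=\Id_\cM\ot\pi_!$. For $K\in\cM\ot\cC_r$ and $m\in\cM$, it follows that
$$
\gamma:\Hom(K,m\bt R_{r+1})\to\Hom(\gamma K,m\bt\QQ[G])
$$
is an equivalence. So the fiber of any map $\gamma K\to m\bt\QQ[G]$ lies in the essential image of $\cM\ot\cC_{r+1}$. By induction, every finite iterated extension of objects of the form $m\bt\QQ[G]$ is equivalent to $\gamma K$ for some $r$ and some $K$.

These iterated extensions form a triangulated subcategory of $\cM\ot\Perf(\QQ[G])$. It is dense, in the sense that every object is a summand of one of its objects. By Thomason's theorem \cite[Theorem 2.1]{Th}, the strictly full dense triangulated subcategories of an essentially small triangulated category correspond bijectively to the subgroups of its Grothendieck group. Here that group is zero by Lemma~\ref{krah}, so our subcategory is the whole category. In particular, there is $K\in\cM\ot\cC_r$ with $\gamma K\simeq\Delta_\cQ\bt\QQ$, where $\QQ$ is the trivial representation.

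The object $K$ is the kernel of an equivariant functor $F:\cQ\to\cQ\ot\cD(\Theta_r)$, and the last equivalence says that $\rho=\Id\ot\pi_!$ is an equivariant retraction of $F$. By Proposition~\ref{two blocks}, the category $\cQ$ embeds equivariantly in a gluing of two copies of $\cQ\ot\cD(\Theta_r)$. That gluing is $G$-combinatorial by Corollary~\ref{Q comb} and Proposition~\ref{closed}.
\end{proof}

\subsection{Partial Serre duality}
Next we use the vanishing of Hochschild homology.

\begin{prop}\label{partial}
There are combinatorial categories $\cE,\cB$ and an embedding $\Phi:\cQ\to\cE\ot\cB$ such that $\Phi^*(\sS_\cE\bt\sH_\cB)=0$.
\end{prop}

\begin{proof}
Set $\cE_1=\cQ$ and $\cB_1=\cQ^\op\ot\cQ$, and let $\cC=\cE_1\ot\cB_1$. Consider
$$
F:\cQ\to\cC=\cQ\ot\cQ^\op\ot\cQ,\qquad F(q)=\Delta_\cQ\bt q.
$$
By the triangle identity for the duality of $\cQ$, evaluation on the last two factors is a retraction of $F$. By \eqref{hochschild} and Lemma~\ref{krah}, we have
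\begin{equation}\label{block vanishing}
F^*(\sS_{\cE_1}\bt\sH_{\cB_1})\simeq\hh_*(\cQ)^*\ot\sH_\cQ=0.
\end{equation}
Let $M$ be the bimodule on $\cC$ provided by Proposition~\ref{two blocks}. We will embed $\langle\cC,\cC\rangle_M$ in the tensor product of two gluings.

Put $\cU=\cE_1^\op\ot\cE_1$ and $\cU'=\cB_1^\op\ot\cB_1$, and regard $M$ as a functor on $\cU\ot\cU'$. By Proposition~\ref{stars}, there is an embedding $\iota:\cU\to\cV=\cI^{\ot r}$. Let $\iota^R$ be its right adjoint, so that $\iota^R\iota\simeq\Id$. Set
$$
\cE_2=\cE_1\ot\cV^\op,\qquad\cB_2=\cB_1\ot\cV,
$$
and define bimodules
\begin{align*}
M_\cE&:\cE_1^\op\ot\cE_2=\cU\ot\cV^\op\to\Perf(\QQ),& M_\cE(u,v)&=\Hom_\cV(v,\iota u),\\
M_\cB&:\cB_1^\op\ot\cB_2=\cU'\ot\cV\to\Perf(\QQ),& M_\cB(u',v)&=M(\iota^Rv,u').
\end{align*}
The gluings $\cE=\langle\cE_1,\cE_2\rangle_{M_\cE}$ and $\cB=\langle\cB_1,\cB_2\rangle_{M_\cB}$ are combinatorial by Proposition~\ref{closed}.

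There are two embeddings of $\cC$ in $\cE\ot\cB$. The first is the inclusion $\kappa_1$ of $\cE_1\ot\cB_1$. The second is
$$
\kappa_2(c)=c\bt\Delta_\cV\in\cC\ot\cV\ot\cV^\op\simeq\cE_2\ot\cB_2,
$$
which is fully faithful because $\End(\Delta_\cV)=\hh^*(\cV)=\QQ$. Clearly $\Hom(\kappa_2-,\kappa_1-)=0$. The bimodule $\Hom(\kappa_1-,\kappa_2-)$ is obtained by contracting $M_\cE\bt M_\cB$ with $\Delta_\cV$. By the triangle identity for $\cV$, it is therefore the functor
$$
(u,u')\mapsto M_\cB(u',\iota u)=M(\iota^R\iota u,u')\simeq M(u,u').
$$
So $\kappa_1$ and $\kappa_2$ extend to an embedding of $\langle\cC,\cC\rangle_M$. Proposition~\ref{two blocks} now gives an embedding
$$
\Phi=\cone(\kappa_1F\to\kappa_2F):\cQ\to\cE\ot\cB.
$$

It remains to show that $\sT=\sS_\cE\bt\sH_\cB$ vanishes on each pair $(\kappa_iFq,\kappa_jFq')$. For objects $e_i\bt b_i\in\cE_i\ot\cB_i$ and $e_j\bt b_j\in\cE_j\ot\cB_j$ with $i\neq j$, we have
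$$
\sT(e_i\bt b_i,e_j\bt b_j)=\Hom(e_j,e_i)^*\ot\Hom(b_i,b_j)=0,
$$
since one of the two factors vanishes by semiorthogonality. For $i=j=1$, the assertion is \eqref{block vanishing}. For $i=j=2$, we obtain the bimodule in \eqref{block vanishing} tensored with the complex $(\sH_\cV\bt\sS_{\cV^\op})(\Delta_\cV,\Delta_\cV)$, which is again zero.
\end{proof}

The conclusion is unchanged if we embed $\cE$ and $\cB$ in larger saturated categories. Embedding them in derived categories of posets gives Theorem~\ref{technical}(2). By Proposition~\ref{stars}, we may and will assume that
\begin{equation}\label{B cube}
\cB=\cI^{\ot N}\quad\text{for some }N\geq1.
\end{equation}

\section{Elliptic fibrations over Calabi--Yau varieties}\label{elliptic}

From now on we work over $\CC$. In this section, which is independent of the previous two, we prove the following criterion.

\begin{theorem}\label{indecomposable}
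Let $Z$ be a connected smooth projective variety of dimension $d\geq 2$ with $\omega_Z\simeq\cO_Z$ and $H^1(Z,\cO_Z)=0$. Let a finite group $G$ act freely on $Z$, preserving the volume form, and arbitrarily on an elliptic curve $E$. Then $X=(E\times Z)/G$ is indecomposable.
\end{theorem}

\begin{remark}
Lin \cite{L2} and Okawa \cite[Section 5]{Ok2} have used the additivity of Hochschild homology to study indecomposability, through the summand given by canonical forms. We use the adjacent degree.
\end{remark}

Consider the vector space
$$
V=\Ext^1_{X\times X}(\Delta_*\cO_X,\Delta_*\omega_X).
$$
An element $\theta\in V$ gives a natural transformation $\theta_c:c\to c\ot\omega_X[1]$, for $c\in\Perf(X)$. We need two lemmas about the vanishing of these maps.

\begin{lemma}\label{splitting}
For a semiorthogonal decomposition $\Perf(X)=\langle\cC_1,\cC_2\rangle$, there is a splitting $V=V_1\oplus V_2$ such that $\theta_c=0$ whenever $\theta\in V_j$ and $c\in\cC_j$.
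\end{lemma}

\begin{proof}
The space $V$ is a graded piece of the space of natural transformations from the identity to the Serre functor. As recalled in Section~\ref{kernels}, the latter is dual to $\hh_*(X)$. Serre duality makes $\theta_c$ into a functional on the cohomology of $\End(c)$, and this functional is the composite of $\theta$ with the canonical map $\End(c)\to\hh_*(X)$. For $c\in\cC_j$, that map factors through $\hh_*(\cC_j)$. By additivity \cite{Ke,Ku}, we have $\hh_*(X)=\hh_*(\cC_1)\oplus\hh_*(\cC_2)$. We take $V_j$ to be the annihilator of $\hh_*(\cC_j)$ in $V$.
\end{proof}

The projection $X\to Z/G$ is smooth, with fibers isomorphic to $E$. For $z\in Z$, write $i_z:E\to X$ for the corresponding fiber. Every object of $\Perf(E)$ is a finite direct sum of shifts of indecomposable sheaves, which we call its \emph{constituents}.

\begin{lemma}\label{slopes}
There is an isomorphism $V\simeq\CC^2$ with the following property. If $\theta=(\alpha,\beta)$ and $\theta_c=0$, then
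$$
\alpha\rk(s)+\beta\deg(s)=0
$$
for every $z\in Z$ and every constituent $s$ of $i_z^*c$.
\end{lemma}

\begin{proof}
The Hochschild--Kostant--Rosenberg isomorphism, expressed through the universal Atiyah class \cite[Section 4]{Ca}, gives
$$
V\simeq H^1(X,\omega_X)\oplus H^0(X,T_X\ot\omega_X).
$$
Here a pair $(\xi,v)$ acts on $c$ by $\Id_c\ot\xi+v\lrcorner\,{\rm at}_c$.

On $E\times Z$, the canonical bundle is equivariantly isomorphic to $\omega_E\bt\cO_Z$. By Hodge symmetry and Serre duality, the vanishing of $H^1(Z,\cO_Z)$ implies that of $H^0(Z,T_Z)=H^0(Z,\Omega_Z^{d-1})$. The K\"unneth formula therefore gives
$$
V\simeq\big(H^1(E,\omega_E)\oplus H^0(E,T_E\ot\omega_E)\big)^G.
$$
Both summands are canonically $\CC$, so $G$ acts trivially on them. Thus $V$ is two-dimensional, and is identified with the analogous space for the curve $E$.

The twisted vector field $v$ is tangent to the fibers of $X\to Z/G$. By the functoriality of the Atiyah class, we have $i_z^*(\theta_c)=\theta_{i_z^*c}$. So if $\theta_c=0$, then $\theta_s=0$ for every constituent $s$ of $i_z^*c$. The trace of $\theta_s$ in $H^1(E,\omega_E)$ is $\rk(s)\,\xi+v\lrcorner\,{\rm tr}({\rm at}_s)$, and ${\rm tr}({\rm at}_s)$ is a fixed nonzero multiple of $\deg(s)$. After rescaling the coordinates, this is the stated relation.
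\end{proof}

\begin{proof}[Proof of Theorem~\ref{indecomposable}]
Suppose that $\Perf(X)=\langle\cC_1,\cC_2\rangle$ with both components nonzero. A nonzero object of $\cC_j$ has nonzero restriction to some fiber. By Lemma~\ref{slopes}, any constituent of that restriction imposes a nontrivial linear condition on $V_j$. So $V_1$ and $V_2$ have dimension at most one, and since they span $V$, they are distinct lines. Applying Lemma~\ref{slopes} again, we find distinct slopes $\mu_1,\mu_2\in\QQ\cup\{\infty\}$ such that, for all $c\in\cC_j$ and all $z$, every constituent of $i_z^*c$ has slope $\mu_j$.

Fix a fiber $i=i_z$, and let $a$ be a classical generator of $\cC_1$, for instance the projection of a generator of $\Perf(X)$. By Atiyah's classification \cite{At}, the constituents of $i^*a$ are semistable, and there are infinitely many stable sheaves of slope $\mu_1$. (For $\mu_1=\infty$, these are the skyscraper sheaves.) Choose one, say $s$, which is not a Jordan--H\"older factor of any constituent of $i^*a$. Stability and Serre duality give $\Hom(s,i^*a)=0$.

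The normal bundle of the fiber is trivial, so
$$
\Hom(i_*s,a)\simeq\Hom(s,i^*a)[-d]=0.
$$
Hence $i_*s$ lies in ${}^\perp\cC_1=\cC_2$. But $s$ is the zeroth cohomology sheaf of $i^*i_*s$, and so is one of its constituents. It must then have slope $\mu_2$, a contradiction.
\end{proof}

\section{Applications}\label{applications}

We can now prove Theorems~\ref{main} and~\ref{cy}. Let $G=\ZZ/3$. Fix $\Phi:\cQ\to\cE\ot\cB$ as in Proposition~\ref{partial}, with $\cB=\cI^{\ot N}$ as in \eqref{B cube}, and set
$$
\cA=\cQ\ot\cB\ot\cE,
$$
with the trivial action of $G$. By Proposition~\ref{trivial action}, this category is $G$-combinatorial. Proposition~\ref{stars} then provides an equivariant embedding
\begin{equation}\label{A in stars}
\cA\to\cD(\Lambda)^{\ot n},\qquad n\geq3.
\end{equation}
We extend scalars to $\CC$ in all of these categories and functors, without changing the notation.

\subsection{A Calabi--Yau hypersurface}
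Let $S$ be the blow-up of $\PP^2$ in the three coordinate points, with $G$ permuting the coordinates $x,y,z$ cyclically. Let $G$ act diagonally on the Fano variety $W=S^n$.

\begin{lemma}\label{hypersurface}
The zero locus $Z$ of a general $G$-invariant section of $\omega_W^{-1}$ is a smooth simply connected variety of dimension $d=2n-1$, with $H^i(Z,\cO_Z)=0$ for $0<i<d$. The group $G$ acts freely on $Z$, and $\omega_Z$ is equivariantly trivial.
\end{lemma}

\begin{proof}
The sections of $\omega_S^{-1}$ are the cubics through the three points. Since a cyclic permutation of three letters has determinant one, $G$ acts on them by permuting the variables. The invariant sections
$$
xyz,\qquad x^2y+y^2z+z^2x,\qquad xy^2+yz^2+zx^2
$$
have no common zero on $S$. Indeed, the first vanishes only on the hexagon of $(-1)$-curves, and on each of these six curves the other two restrict to a basis of $H^0(\PP^1,\cO(1))$. Taking external products, we see that the invariant anticanonical system of $W$ has no base points.

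The fixed points of $G$ on $S$ are the three points $(1:\zeta:\zeta^2)$ with $\zeta^3=1$, so $W^G$ is finite. By Bertini's theorem, a general $Z$ is smooth and avoids $W^G$. It is connected and simply connected by the Lefschetz theorem. The remaining assertions follow from adjunction and the equivariant exact sequence
\begin{equation}\label{ideal sequence}
0\to\omega_W\to\cO_W\to\cO_Z\to0.\qedhere
\end{equation}
\end{proof}

Let $C_g$, for $g\in G$, be the three exceptional curves of $S\to\PP^2$. The sheaves $\cO_S$ and $\cO_{C_g}$ are exceptional, and the $\cO_{C_g}$ are mutually orthogonal. Moreover, $\Hom(\cO_S,\cO_{C_g})=\CC$ and $\Hom(\cO_{C_g},\cO_S)=0$. Thus the restriction maps $\cO_S\to\cO_{C_g}$ define an equivariant embedding
\begin{equation}\label{star in S}
\cD(\Lambda)\to\Perf(S).
\end{equation}
Together with \eqref{A in stars}, this gives an equivariant embedding of $\cA$ in $\Perf(W)$. Let $\psi:\cA\to\Perf(Z)$ be its composite with restriction to $Z$. Since $G$ acts trivially on $\cA$, the functor $\psi$ lifts to $\Perf(Z)^G$, and so $G$ acts on each complex $\Hom_Z(\psi a,\psi a')$.

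\begin{lemma}\label{restriction}
The cone of $\sH_\cA\to\psi^*\sH_{\Perf(Z)}$ is $\sS_\cA[-d]$. The group $G$ acts trivially on the cohomology of $\Hom_Z(\psi a,\psi a')$ for all $a,a'\in\cA$.
\end{lemma}

\begin{proof}
Regard $a$ and $a'$ as equivariant objects on $W$. The sequence \eqref{ideal sequence} and Serre duality give a natural triangle of complexes of $G$-modules
$$
\Hom_W(a,a')\to\Hom_Z(\psi a,\psi a')\to\Hom_W(a',a)^*[1-2n].
$$
As the embedding of $\cA$ is equivariant for the trivial action, the outer terms are $\sH_\cA(a,a')$ and $\sS_\cA(a,a')[-d]$, with $G$ acting trivially. Both assertions follow.
\end{proof}

\subsection{Powers of an indecomposable variety}
Let $E$ be the elliptic curve with a group automorphism of order three, and let $G$ act through it. Set
$$
X=(E\times Z)/G.
$$
Let $\chi$ be the character by which $G$ acts on the tangent space at the origin $0\in E$. The canonical bundle of $X$ is the flat line bundle associated with $\chi^{-1}$, so it has order three. By Lemma~\ref{hypersurface} and Theorem~\ref{indecomposable}, the variety $X$ is indecomposable. This proves Theorem~\ref{main}(1).

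\begin{lemma}\label{Psi}
There is a functor $\Psi:\cI\ot\cA\to\Perf(X)$ such that the cone of $\sH_{\cI\ot\cA}\to\Psi^*\sH_{\Perf(X)}$ is $\sH_\cI\bt\sS_\cA[-d]$.
\end{lemma}

\begin{proof}
The skyscraper sheaf at the origin has $\End_E(\cO_0)=\CC\oplus\chi[-1]$. Consider the objects $b_0=\cO_0\ot\chi$ and $b_1=\cO_0[1]$ of $\Perf(E)^G$. Since $\chi$ and $\chi^2$ are nontrivial, both objects are exceptional there, and
$$
\Hom_E(b_0,b_1)^G=\CC,\qquad\Hom_E(b_1,b_0)^G=0.
$$
A nonzero map $b_0\to b_1$ therefore defines an embedding $\cI\to\Perf(E)^G$.

By \'etale descent, $\Perf(X)\simeq\Perf(E\times Z)^G$. We define $\Psi(b\bt a)=b\bt\psi a$, with the diagonal equivariant structure. By the second assertion of Lemma~\ref{restriction},
\begin{align*}
\Hom_X(\Psi(b\bt a),\Psi(b'\bt a'))&=\big(\Hom_E(b,b')\ot\Hom_Z(\psi a,\psi a')\big)^G\\
&\simeq\Hom_E(b,b')^G\ot\Hom_Z(\psi a,\psi a').
\end{align*}
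In other words, $\Psi^*\sH_{\Perf(X)}\simeq\sH_\cI\bt\psi^*\sH_{\Perf(Z)}$. Now apply the first assertion of that lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Consider the functor
$$
\Psi^{\ot N}:(\cI\ot\cA)^{\ot N}\to\Perf(X)^{\ot N}\simeq\Perf(X^N).
$$
For a subset $J\subset\{1,\dots,N\}$, let $\sT_J$ be the bimodule on the source which is the external product of $\sS$ on the copies of $\cA$ indexed by $J$, and of $\sH$ on all the other factors, including all $N$ copies of $\cI$. By Lemma~\ref{Psi}, the cone of
\begin{equation}\label{error}
\sH_{(\cI\ot\cA)^{\ot N}}\to(\Psi^{\ot N})^*\sH_{\Perf(X^N)}
\end{equation}
has a finite filtration whose graded pieces are shifts of the $\sT_J$ with $J\neq\emptyset$.

Write the $i$th copy of $\cA$ as $\cQ\ot\cB_{(i)}\ot\cE_{(i)}$. The $N$ copies of $\cI$ together form one more copy of $\cB=\cI^{\ot N}$, which we call $\cB_{(N+1)}$. Regroup the factors as
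$$
(\cI\ot\cA)^{\ot N}\simeq\cQ^{\ot N}\ot\cB_{(1)}\ot\bigotimes_{i=1}^N\big(\cE_{(i)}\ot\cB_{(i+1)}\big).
$$
Using $\Phi$ in each of the last $N$ factors, we obtain an embedding
$$
\Xi:\cR=\cQ^{\ot N}\ot\cB\ot\cQ^{\ot N}\to(\cI\ot\cA)^{\ot N}.
$$

Let $J$ be nonempty, and let $i$ be its largest element. Then $\sT_J$ is an external product with respect to the new grouping, and its factor on $\cE_{(i)}\ot\cB_{(i+1)}$ is $\sS_\cE\bt\sH_\cB$. By Proposition~\ref{partial}, we have $\Xi^*\sT_J=0$. So \eqref{error} becomes an equivalence after restriction along $\Xi$, which means that
$$
\Psi^{\ot N}\circ\Xi:\cR\to\Perf(X^N)
$$
is an embedding.

For $m\geq N$, tensoring with the identity gives an embedding of the nonzero saturated category $\cR\ot\Perf(X^{m-N})$ in $\Perf(X^m)$. Its image is admissible. Since it has $\cQ$ as a tensor factor, its Grothendieck group and Hochschild homology vanish, by Lemma~\ref{krah} and the K\"unneth formula.
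\end{proof}

\subsection{Products with a Fano variety}

\begin{proof}[Proof of Theorem~\ref{cy}]
Take $Z$ as in Lemma~\ref{hypersurface}. Since $I$ is a full subposet of $\Lambda$, the functor \eqref{star in S} gives an embedding $\beta:\cB=\cI^{\ot N}\to\Perf(S^N)$. Consider the composite
$$
\cQ\ot\cB\ot\cQ\xrightarrow{\ \Id\ot\Phi\ }\cQ\ot\cB\ot\cE\ot\cB=\cA\ot\cB
\xrightarrow{\ \psi\ot\beta\ }\Perf(Z\times S^N).
$$
By Lemma~\ref{restriction}, the failure of $\psi\ot\beta$ to be fully faithful is measured by the bimodule $\sS_\cA[-d]\bt\sH_\cB$. This restricts to zero along $\Id\ot\Phi$, by Proposition~\ref{partial}. So the composite is an embedding, and its image $\cP$ is a phantom as before.

Let $G$ act on $Z\times S^N$ through the first factor only. Every object of $\cP$ admits an equivariant structure, and so has $G$-stable support. On the other hand, a nonzero subcategory of the form $\Perf(Z)\ot\cC$ contains an object $\cO_z\bt c$ with $c\neq0$. The support of that object is not $G$-stable, since $G$ acts freely on $Z$. Hence $\cP$ is not of this form.
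\end{proof}

\section{Epilogue: smaller examples}

The integers $n$ and $N$ come from repeated simplicial approximation, and we have not estimated them. Nor does our argument determine the first decomposable power of $X$, so it does not say which power of $X$ is the variety $Y$ of Corollary~\ref{square}. We end with two questions that it leaves open.

\begin{q}
Is the product of two indecomposable surfaces indecomposable?
\end{q}

\begin{q}
Can a product of two indecomposable varieties have a semiorthogonal decomposition in which both components have nonzero Hochschild homology? In particular, can it contain an exceptional object?
\end{q}

\end{document}
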